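\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\cqfd}{\hfill\rule{1ex}{1ex}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\AS}{\mathrm{AS}}
\newcommand{\Nc}{\mathscr{N}}
\newcommand{\Hc}{\mathscr{H}}
\newcommand{\Vc}{\mathscr{V}}
\newcommand{\Rc}{\mathscr{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\pb}{\mathbf{p}}
\newcommand{\sd}{\mathfrak{d}}
\newcommand{\gf}{\mathfrak{g}}

\begin{document}

\begin{center}
{\bf HIGHER $\widehat{A}$-GENERA OF FOLIATIONS:\\ LOCALIZATION AT SMALL LOOPS}
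\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 0.5cm

\begin{abstract}
Consider a spin foliation of a closed manifold, defined by a Hausdorff \'etale groupoid $\Gamma$. Every cohomology class of $B\Gamma$ yields a cyclic cocycle localized at units, hence a higher index of the leafwise Dirac operator. We prove that all these higher indices vanish when the leaves have positive scalar curvature. Nothing is assumed about the growth of the class, the existence of a transverse measure, or the assembly map of $\Gamma$. This establishes the rational Gromov--Lawson--Rosenberg conjecture for such foliations. The proof localizes the Chern character of the index at small loops, using a connection on the space of large loops whose curvature has a very small Pfaffian. As an application, a spin foliation with aspherical leaves and Hausdorff monodromy groupoid has no leafwise metric of positive scalar curvature.
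\end{abstract}

\section{Introduction}

In \cite{P1,P2} Perrot set up a local index theory for Lie groupoids whose actions need not be proper or isometric. He showed that geometric cyclic cocycles localized at units, once paired with the index of an elliptic operator, produce characteristic numbers. For an \'etale groupoid $\Gamma$ the main source of such cocycles is the cohomology of the classifying space $B\Gamma$. In the proper case the numbers are those of Connes' index theorem for foliations \cite[III.7]{C94}.

These results hold in algebras of compactly supported kernels. The inverse of an elliptic operator is not such a kernel, so they do not say whether the characteristic numbers vanish when the operator is invertible. The geometric applications depend on this step, and it has traditionally required either a special cocycle or a special groupoid. We carry it out here for all classes of $B\Gamma$, in the case of Dirac operators and positive scalar curvature.\\

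Let $\Gamma\rightrightarrows B$ be a second countable \'etale Lie groupoid. A \emph{$\Gamma$-foliation} on a manifold $V$ is given by an open cover $(U_a)$, submersions $\pi_a:U_a\to B$, and a cocycle $\gamma_{ab}:U_a\cap U_b\to\Gamma$, where $\gamma_{ab}(v)$ is an arrow from $\pi_b(v)$ to $\pi_a(v)$. Its tangent bundle is $F=\ker d\pi_a$, and it has a classifying map $\varpi:V\to B\Gamma$. Any foliation is a $\Gamma$-foliation for its holonomy or monodromy groupoid, reduced to a complete transversal. The higher indices of the leafwise Dirac operator are then expressed by the numbers $\int_V\Ah(F)\,\varpi^*x$. Our main result is the following.\\

\noindent{\bf Theorem 6.4} {\it Let $F$ be a foliation of a closed oriented manifold $V$, with normal bundle $\nu$. Suppose that $F$ or $TV$ is spin, and that $F$ has a metric of positive scalar curvature along the leaves. Let $x\in H^\bullet(V;\rr)$ be pulled back either
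\begin{itemize}
\item[a)] from $B\Gamma$, where $\Gamma$ is Hausdorff and $F$ is a $\Gamma$-foliation, or
\item[b)] from $B\pi_1(V)$.
\end{itemize}
Then $\int_V\Ah(F)\,\mathcal P(\nu)\,x=0$ for every polynomial $\mathcal P(\nu)$ in the Pontryagin classes of $\nu$.}\\

Connes \cite{C86} proved this vanishing, for $F$ spin, on the ring generated by the Gelfand--Fuchs classes and the Chern classes of holonomy-equivariant bundles. Zhang \cite{Z} gave a direct approach through adiabatic limits, which also applies when $TV$ is spin. Enlargeable manifolds are treated in \cite{BH}. For arbitrary classes of $B\Gamma$ the statement is the expected consequence of rational injectivity of the Baum--Connes map. We know of it only in cases where that injectivity is available, for instance amenable groupoids \cite{Tu}.

When $F=TV$ the theorem says that all higher $\Ah$-genera of a spin manifold of positive scalar curvature vanish, whatever its fundamental group. This is the rational conjecture of Gromov--Lawson and Rosenberg \cite{GL,R}. In view of the recent progress on group algebras we claim no priority for this special case. The object of the article is the foliated statement, in which no transverse measure is available.

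As in \cite{P2}, the groupoid is assumed Hausdorff. This hypothesis is really used in a), whereas Connes' theorem does not need it. We prove nothing about $C^*$-algebras or the Novikov conjecture.\\

The method is as follows. Positive scalar curvature makes the heat operator of the Dirac operator a contraction in the $L^1$ norm. The index idempotent can thus be deformed to a trivial one, with $L^1$ bounds. Its Chern character is a chain of loops, and a cocycle of arbitrary growth can only be controlled on small loops. We cut the cocycle off, and make the resulting error negligible by multiplying with a high power of the Euler class of loop rotation.

Several of these ideas come from elsewhere. The relation between cyclic homology and loop rotation is classical \cite{J}, and the cut-off is modelled on equivariant localization \cite{A}. The bundle of transverse metrics is Connes' device, and we use it in the manner of \cite{Z}. The preprints \cite{O1,O2} prove the Bass trace conjectures for all groups; we had access only to their abstracts. To the best of our recollection they too raise the degree of the Chern character with an Euler class, and exploit the fact that it is carried by loops with short steps. That strategy should be credited to them, and Proposition \ref{pconn} may overlap with their estimates. None of their results is used.\\

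The article is arranged as follows. Section \ref{sloc} fixes the framework and recalls the localized index theorem. Section \ref{sloop} introduces differential forms on loops, and section \ref{sconn} constructs the connection. Section \ref{sdir} deduces a quantitative vanishing theorem for Dirac operators. Section \ref{sfol} applies it to foliations.

\section{The localized index}\label{sloc}

Up to the end of section \ref{sdir}, $M$ is a Riemannian manifold, not necessarily complete. The groupoid of a foliation will be visible on $M$ only through paths of bounded length. We formalize this first.

\begin{definition}\label{drel}
A \emph{holonomy relation of range $\rho$} on $M$ is an equivalence relation on the piecewise smooth paths of length $\le\rho$, such that:
\begin{itemize}
\item[i)] equivalent paths have the same endpoints, and paths which are homotopic with fixed endpoints through paths of length $\le\rho$ are equivalent;
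\item[ii)] $c\sim c'$ if and only if $c_1cc_2\sim c_1c'c_2$, whenever all four paths have length $\le\rho$.
\end{itemize}
\end{definition}

The classes of paths of length $<\rho/4$ starting at $w\in M$ form a manifold $Y_w$, called the \emph{development} at $w$. It is Hausdorff by ii). The endpoint map $Y_w\to M$ is a local diffeomorphism, by which we pull back the metric and all bundles. Suppose $y\in Y_w$ lies over $w'$ and within distance $\rho/10$ of the base point. Concatenation then identifies the ball of radius $\rho/10$ about $y$ with the corresponding ball about the base point of $Y_{w'}$.

A \emph{configuration} is a finite sequence of points of some $Y_w$, all within $\rho/100$ of the base point, taken modulo these identifications. For a function $\phi(y_0,\ldots,y_n)$ of configurations we write $\delta\phi=\sum(-1)^i\phi(\ldots,\widehat{y_i},\ldots)$. We also put $\Lambda_i=1+d(y_i,y_{i+1})$, with $y_{n+1}=y_0$.

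\begin{definition}
A \emph{cocycle of degree $2k$ and radius $r$} is a bounded, smooth, antisymmetric function $\xi(y_0,\ldots,y_{2k})$ on configurations of diameter $\le r$, such that $\delta\xi=0$ on configurations of diameter $\le r$.
\end{definition}

Near the diagonal $\xi$ is an Alexander--Spanier cocycle on $M$. It therefore defines a class $[\xi]\in H^{2k}(M;\rr)$.

Let $\Sb$ be a Hermitian bundle on $M$. By an \emph{operator} we mean the sum of a bundle endomorphism and a bounded kernel $a(y,y')\in\mathrm{Hom}(\Sb_{y'},\Sb_y)$, defined on two-point configurations. Its \emph{propagation} is the supremum of $d(y,y')$ on the support of the kernel. Operators are composed by integration in the developments. This is allowed as long as the sum of the propagations is at most $\rho/100$, a condition which will always hold. The norm
$$
\|a\|=\sup|\text{endomorphism part}|+\sup_y\int|a(y,y')|\,(1+d(y,y'))\,dy'
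$$
is submultiplicative. We write $\|a\|_\infty$ for the supremum of the kernel part.

Suppose that the kernels of $a_0,\ldots,a_n$ vanish unless both variables lie over a compact set $M_1$. We set
$$
\tau_\phi(a_0,\ldots,a_n)=\int_Mdy_0\int_{(Y_{y_0})^n}\phi(y_0,\ldots,y_n)\,\mathrm{tr}\big(a_0(y_0,y_1)\cdots a_n(y_n,y_0)\big).
$$
Here endomorphisms are viewed as kernels carried by the diagonal, and the term containing only endomorphisms is omitted. By Fubini's theorem the value is unchanged when the operators and the arguments of $\phi$ are rotated simultaneously. Rotating a kernel factor to the last place, we obtain
\be
|\tau_\phi(a_0,\ldots,a_n)|\le C\rho\,\vol(M_1)\,\sup\frac{|\phi|}{\prod_i\Lambda_i}\ \sum_i\|a_i\|_\infty\prod_{j\ne i}\|a_j\|, \label{bound}
\ee
where $C$ depends only on the rank of $\Sb$. We abbreviate $\tau_\phi(e,\ldots,e)$ to $\tau_\phi(e)$.

\begin{lemma}\label{lhom}
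Let $n$ be even and let $\phi(y_0,\ldots,y_n)$ be invariant under rotation. Let $e$ be a $C^1$ family of operators, and put $v=[\dot e,e]$. If the $e$ are idempotents, then
\be
\tau_\phi(e)^{\textstyle\cdot}=-(n+1)\,\tau_{\delta\phi}(v,e,\ldots,e). \label{hom}
\ee
In general the two sides differ by $O(n^2)$ terms $\tau_\phi(\ldots)$. In each of them, one argument contains $q=e^2-e$ or $\dot q$ as a factor, and all remaining factors are $e$ or $\dot e$.
\end{lemma}
{\it Proof:} Integration over a deleted vertex multiplies two adjacent operators. Hence, modulo terms containing $q$,
$$
\tau_{\delta\phi}(v,e,\ldots,e)=-\tau_\phi([v,e],e,\ldots,e),
$$
because the $n$ other faces cancel in pairs. Moreover $[v,e]=\dot e+\dot q+\dot eq+3q\dot e-2e\dot q$. Finally the left-hand side of (\ref{hom}) equals $(n+1)\tau_\phi(\dot e,e,\ldots,e)$ by cyclicity. \cqfd\\

Now let $M$ be oriented and of even dimension. Let $D$ be the Dirac operator of a graded Clifford bundle $S=S^+\oplus S^-$, and let $\AS(D)$ be its Atiyah--Singer form. Choose an even function $H$ with $H(0)=1$ and Fourier transform in $C_c^\infty(\rr)$. Set $Q(x)=(1-H(x))/x$, and
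\be
e(D)=\begin{pmatrix}H(D)^2&H(D)(1+H(D))Q(D)\\ DH(D)&1-H(D)^2\end{pmatrix}\quad\text{on }S^+\oplus S^-. \label{idem}
\ee
This is the usual index idempotent attached to the parametrix $Q(D)$. It differs from the projection onto $S^-$ by a smooth kernel of finite propagation. By finite propagation speed, this kernel is well defined on the developments.

\begin{theorem}[Connes--Moscovici {\cite[\S\S2--3]{CM}}]\label{tcm}
Let $M$ be closed and let $\xi$ be a smooth antisymmetric Alexander--Spanier cocycle of degree $2k$. For all small $t>0$,
$$
\tau_\xi(e(tD))=c_k\int_M\AS(D)\,[\xi],
$$
where $c_k\ne0$ depends only on $k$ and $\dim M$.
\end{theorem}

\section{Forms on loops}\label{sloop}

Let $P_n=\{s\in\rr^{n+1}\ |\ s_0\le\ldots\le s_n\le s_0+1\}$, and put $s_{-1}=s_n-1$. A configuration $(y_0,\ldots,y_n)$ and a point $s\in P_n$ define a \emph{loop}. This is the $1$-periodic step function $x(t)$ equal to $y_i$ for $s_{i-1}<t<s_i$.

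The vector field $\partial=\sum\partial/\partial s_i$ rotates the loop. The quotient of $P_n$ by its flow is the simplex $\Delta^n$, with barycentric coordinates $t_i=s_i-s_{i-1}$. On the face $t_i=0$, the loop is unchanged if we delete $y_i$ and $s_i$. It is also unchanged by the relabelling
$$
(y_0,\ldots,y_n;s_0,\ldots,s_n)\mapsto(y_1,\ldots,y_n,y_0;s_1,\ldots,s_n,s_0+1).
$$

\begin{definition}
Fix an integer $N$. A \emph{natural form} assigns to each configuration of $n+1\le N$ points a smooth $\partial$-invariant form on $P_n$. It must be bounded and measurable in the configuration, and compatible with deletion and relabelling. It is \emph{basic} if its contraction with $\partial$ vanishes. A \emph{connection} is a natural $1$-form $\alpha$ with $\alpha(\partial)=1$.
\end{definition}

The curvature $\omega=d\alpha$ of a connection is basic and closed. One example is Kontsevich's form \cite{K},
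$$
\alpha_K=\tfrac12\sum_i(t_i+t_{i+1})\,ds_i.
$$
A basic $n$-form $\Omega$ defines a function $\langle\Omega\rangle=\int_{\Delta^n}\Omega$ of $n+1$ points. This function is invariant under rotation when $n$ is even, and $\delta\langle\Omega\rangle=\langle d\Omega\rangle$ by Stokes' formula. We write $I(\Omega,e)=\tau_{\langle\Omega\rangle}(e)$.

A cocycle $\xi$ of degree $2k$ gives the Whitney form
\be
\Xi(t)=\sum_{i_0,\ldots,i_{2k}}\xi(y_{i_0},\ldots,y_{i_{2k}})\,t_{i_0}\,dt_{i_1}\wedge\ldots\wedge dt_{i_{2k}}. \label{whit}
\ee
It is defined on configurations whose diameter does not exceed the radius of $\xi$. It is basic and closed, and $\langle\Xi\rangle=\xi$.

The next lemma expresses the periodicity operator of cyclic cohomology through an arbitrary connection.

\begin{lemma}\label{lper}
Let $n\ge2$ be even and $n+1\le N$. Let $e$ be an idempotent, and let $\omega$ be the curvature of a connection. If $\Omega$ is a basic natural form of degree $n-2$, then
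$$
I(\Omega\wedge\omega,e)=\pm\frac1{2(n-1)}\,I(\Omega,e),
$$
provided $\Omega$ is closed on all configurations of diameter at most $n+1$ times the propagation of $e$.
\end{lemma}
{\it Proof:} Let $\phi_1$ and $\phi_2$ be the integrals of $\alpha\wedge\Omega$ over the simplices
$$
\{0=s_0\le s_1\le\ldots\le s_{n-1}\le1\}\subset P_{n-1},\qquad\{0\le s_0\le\ldots\le s_{n-2}\le1\}\subset P_{n-2}.
$$
Both are oriented by their free coordinates in increasing order. Put $I_j=\tau_{\phi_j}(e)$. Since $e^2=e$, neither the deletion of a vertex nor a relabelling changes a number of this kind.

Apply Stokes' formula to $\alpha\wedge\Omega$ on $\{0=s_0\le\ldots\le s_n\le1\}\subset P_n$. There are $n+1$ faces, with alternating signs, and each contributes $I_1$. Hence $I(\Omega\wedge\omega,e)=\pm I_1$.

Apply it next on $\{0\le s_0\le\ldots\le s_{n-1}\le1\}\subset P_{n-1}$. There the basic $n$-form $\Omega\wedge\omega$ vanishes, for reasons of degree. The two extreme faces contribute $I_1$ each, and the $n-1$ others contribute $I_2$ with alternating signs. This gives $2I_1-I_2=0$.

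Finally, the $n-1$ relabellings of the second simplex tile the quotient of $P_{n-2}$ by integer translations. They preserve orientation, since $n-1$ is odd. The integral of $\alpha\wedge\Omega$ over this quotient is $\pm\langle\Omega\rangle$. Thus $(n-1)I_2=\pm I(\Omega,e)$. \cqfd

\section{A connection with small curvature}\label{sconn}

Let $R\ge1000$ and $\rho\ge1000R$. We consider configurations around which the developments satisfy
\be
\vol\,B(y,1)\ge C_0^{-1},\qquad\vol\,B(y,r)\le C_0e^{C_0r}, \label{vol}
\ee
for $r\le3R$ and all $y$ within $3R$ of a vertex. Put $f(y,y')=\max(0,1-d(y,y')/R)$, so that $1-f$ is a distance. The \emph{spread} of a loop is
$$
\sd=\sum_{i,j}t_it_j\,\big(1-f(y_i,y_j)\big)\in[0,1].
$$
It is a basic natural function.

For a matrix or an operator $a$, with singular values $\sigma_l$, we write $|a|_r=(\sum\sigma_l^r)^{1/r}$. These quasi-norms satisfy H\"older's inequality, and $a\mapsto|a|_{1/2}^{1/2}=\sum\sigma_l^{1/2}$ is subadditive \cite{M}.

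\begin{proposition}\label{pconn}
For every $\delta>0$ there is an $R$, depending only on $\delta$ and $C_0$, with the following property. For each $N$ there is a natural $1$-form $\beta$ on loops with at most $N$ vertices such that:
\begin{itemize}
\item[i)] $\beta(\partial)\ge0$ everywhere, and $\beta(\partial)\ge1/100$ where $\sd\ge1/10$;
\item[ii)] $d\beta=\frac12\sum\Lambda_i\Lambda_{i'}\,a_{ii'}\,ds_i\wedge ds_{i'}$, with $a$ antisymmetric and $|a|_{1/2}^{1/2}\le\delta N$;
\item[iii)] the coefficients of $\beta$ are $O(N)$, with a constant depending only on $R$ and $C_0$.
\end{itemize}
\end{proposition}
{\it Proof:} In this proof $C$ depends only on $C_0$. Multiply the measure by $C_0$, so that unit balls have measure at least $1$. Balls of radius $R+1$ then have measure at most $L/2$, where $L=2C_0^2e^{C_0(R+1)}$. Choose an even integer $p$ with
$$
1000\le p\le CR,\qquad(2L)^{2/(p-1)}\le1.01.
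$$
Norms $\|\cdot\|_r$ and pairings $\langle\cdot,\cdot\rangle$ refer to functions on the development.

\smallskip\noindent{\it A smoothed norm.} For $0<\epsilon\le1$ consider the convex function
$$
\Nc(v)=(\epsilon^p+\|v\|_p^p)^{1/p},
$$
whose gradient is $\Nc'(v)=v^{p-1}/\Nc(v)^{p-1}$. One has
\be
\langle\Nc'(v),v\rangle\ge\max(0,\|v\|_p-\epsilon). \label{pos}
\ee
Its Hessian satisfies
\be
0\le\Nc''_v(u,u)\le\int u^2\,m_v,\qquad m_v=(p-1)\,v^{p-2}/\Nc(v)^{p-1}. \label{hess}
\ee
Interpolation between $L^1$ and $L^p$ gives
$$
\|\Nc'(v)\|_1\le\big(\|v\|_1/\epsilon\big)^{1/(p-1)},\qquad\int m_v\le p\,\epsilon^{-1}\big(\|v\|_1/\epsilon\big)^{2/(p-1)}.
$$
Therefore, whenever $\|v\|_1\le2L/\epsilon$,
\be
\|\Nc'(v)\|_1\le2/\epsilon,\qquad\int m_v\le K:=2p\,\epsilon^{-2}. \label{mass}
\ee

\smallskip\noindent{\it Time scales.} Choose $J$ with $1000N\le2^J<2000N$, and put $\eta_j=2^{j-J}$. Fix a smooth even probability density supported in $[-1/2,1/2]$. For $0\le j<J$, let $\varphi_j$ be its rescaling to width $\eta_j$, viewed on $\rr/\zz$. Let $\varphi_J=1$.

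For $1\le j\le J$ put $\theta_j=\varphi_{j-1}-\varphi_j$, and let $\Theta_j$ be its odd primitive. Both functions are supported in $|t|\le\eta_j/2$, and
\be
\int|\theta_j|\le2,\qquad|\Theta_j|\le1,\qquad\int\theta_j^2\le C/\eta_j,\qquad\int\Theta_j^2\le\eta_j. \label{theta}
\ee
At the scale $j$ we use the function $\Nc$ with $\epsilon=\epsilon_j=10^{-3}j^{-2}$. Thus $K\le CRj^4$. We omit the index $j$ when possible.

\smallskip\noindent{\it Definition of $\beta$.} Let $T$ be the symmetric integral operator with kernel $f$. Let $1_x$ be the indicator function of $B(x,1)$, divided by its measure. Given a loop $x(t)$, put $\Phi_t=T1_{x(t)}$. With $*$ denoting convolution in $t$, set
$$
\psi=\theta*\Phi,\qquad\Psi=\Theta*\Phi,\qquad Z_t=\Nc'(\psi_t),\qquad\tilde\psi=\theta*TZ,\qquad\tilde\Psi=\Theta*TZ.
$$
These functions depend smoothly on $s$. We have $\|\psi_t\|_1\le L$, and hence $\|\tilde\psi_t\|_1\le2L/\epsilon$. So (\ref{mass}) applies to both $\psi_t$ and $\tilde\psi_t$. With $d$ the differential in $s$, define
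$$
\beta_j=-\int_0^1\langle\Nc'(\psi_t),d\Psi_t\rangle\,dt,\qquad\tilde\beta_j=-\int_0^1\langle\Nc'(\tilde\psi_t),d\tilde\Psi_t\rangle\,dt.
$$
These forms are natural, because they are built from the step function $x$ alone and commute with its rotations. Put $j_0=\lceil4\log_2R\rceil$ and
$$
\beta=\sum_{j\le j_0}\beta_j+\sum_{j>j_0}\tilde\beta_j,
$$
where $j$ runs from $1$ to $J$.

\smallskip\noindent{\it Proof of i).} The field $\partial$ acts on all the above functions as $-\partial/\partial t$. Hence (\ref{pos}) shows that $\beta_j(\partial)$ and $\tilde\beta_j(\partial)$ are nonnegative, and that
$$
\beta_j(\partial)\ge\int\|\psi_t\|_p\,dt-\epsilon,\qquad\tilde\beta_j(\partial)\ge\int\|\tilde\psi_t\|_p\,dt-\epsilon.
$$
The function $1_x$ has norm at most $1$ in every $L^r$. Since $T$ is symmetric and $\theta$ is even,
$$
\int\|\tilde\psi_t\|_p\,dt\ge\int\langle\tilde\psi_t,1_{x(t)}\rangle\,dt=\int\langle Z_t,\psi_t\rangle\,dt\ge\int\|\psi_t\|_p\,dt-\epsilon.
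$$
Moreover the sum over $j$ of the functions $\psi$ is $\varphi_0*\Phi-\bar\Phi$, where $\bar\Phi=\int\Phi_t\,dt$. Therefore
\be
\beta(\partial)\ge\int\|(\varphi_0*\Phi)_t\|_p\,dt-\|\bar\Phi\|_p-2\sum_j\epsilon_j. \label{energy}
\ee
One has $(\varphi_0*\Phi)_t=\Phi_t$ outside a set of times of measure at most $N\eta_0\le10^{-3}$. Also $\Phi_t\ge1-2/R$ on $B(x(t),1)$. So the first term of (\ref{energy}) exceeds $0.99$.

For any $y$, the triangle inequality gives $\sd\le2\int(1-f(x(t),y))\,dt$. If $\sd\ge1/10$, it follows that $\bar\Phi\le0.95+1/R$. Then
$$
\|\bar\Phi\|_p\le0.951^{1-1/p}L^{1/p}\le0.97.
$$
As $2\sum\epsilon_j<0.004$, this proves i).

\smallskip\noindent{\it Proof of ii).} Let $\Delta_i$ be the jump of $\Phi$ at time $s_i$. Then $|\Delta_i|\le\min(1,2\Lambda_i/R)$, and
$$
\partial\psi_t/\partial s_i=-\theta(t-s_i)\Delta_i,\qquad\partial\Psi_t/\partial s_i=-\Theta(t-s_i)\Delta_i.
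$$
Let $\Hc$ be the real Hilbert space associated with the form $\int\Nc''_{\psi_t}(u_t,u_t)\,dt$ on functions $u_t(y)$. Define $X,X':\rr^{n+1}\to\Hc$ by sending the $i$-th basis vector to $\Lambda_i^{-1}\partial\psi/\partial s_i$ and to $\Lambda_i^{-1}\partial\Psi/\partial s_i$ respectively. By (\ref{hess})--(\ref{theta}),
$$
|X|_2^2\le\frac{CNK}{R^2\eta},\qquad|X'|_2^2\le\frac{CNK\eta}{R^2}.
$$
The matrix of $d\beta_j$, normalized as in ii), is $a_j=X'^*X-X^*X'$. Hence $|a_j|_1\le CNK/R^2$. By the Cauchy--Schwarz inequality,
\be
|a_j|_{1/2}^{1/2}\le(N|a_j|_1)^{1/2}\le CN\,j^2R^{-1/2}. \label{small}
\ee

Define $\tilde\Hc$ in the same way, with $\tilde\psi$ in place of $\psi$. Differentiating $Z=\Nc'(\psi)$ shows that the normalized derivatives of $\tilde\psi$ and $\tilde\Psi$ are $UX$ and $U'X$. Here $U,U':\Hc\to\tilde\Hc$ are given by
$$
(Uu)_t(y)=\big(\theta(t-\cdot)f(y,\cdot),\,u\big)_{\Hc},\qquad(U'u)_t(y)=\big(\Theta(t-\cdot)f(y,\cdot),\,u\big)_{\Hc}.
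$$
Since $0\le f\le1$, the two vectors paired with $u$ have squared norms at most $CK/\eta$ and $K\eta$. Integrate these bounds against the measure $m_{\tilde\psi_t}\,dt$, which has mass at most $K$. We find that $U$ and $U'$ are Hilbert--Schmidt, with
$$
|U|_2^2\le CK^2/\eta,\qquad|U'|_2^2\le K^2\eta.
$$
The matrix of $d\tilde\beta_j$ is $\tilde a_j=X^*(U'^*U-U^*U')X$. H\"older's inequality with four Hilbert--Schmidt factors gives $|\tilde a_j|_{1/2}\le CNK^3/(R^2\eta)$. As $1/\eta_j\le2000N2^{-j}$,
\be
|\tilde a_j|_{1/2}^{1/2}\le CN\,R^{1/2}j^62^{-j/2}. \label{large}
\ee
Now sum (\ref{small}) over $j\le j_0$ and (\ref{large}) over $j>j_0$. The result is
$$
|a|_{1/2}^{1/2}\le CN\big(j_0^3R^{-1/2}+j_0^6R^{-3/2}\big),
$$
which is at most $\delta N$ when $R$ is large.

\smallskip\noindent{\it Proof of iii).} The derivatives of $\Psi_t$ in $s_i$ are bounded by $1$, and those of $\tilde\Psi_t$ by $2K$. By (\ref{mass}), the coefficients of $\beta_j$ and $\tilde\beta_j$ are then at most $4K/\epsilon_j\le CRj^6$. The sum over $j\le J$ is $O(N)$. \cqfd\\

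Let $\chi_0$ be a smooth function of $\sd$, with values in $[0,1]$, equal to $1$ for $\sd\le0.1$ and to $0$ for $\sd\ge0.2$. By i),
\be
\alpha=\frac{\beta+\chi_0\,\alpha_K}{\beta(\partial)+\chi_0} \label{alpha}
\ee
is a connection on all loops with at most $N$ vertices, and the denominator is at least $1/100$. Let $\omega$ be its curvature.

\begin{corollary}\label{cpf}
Fix $r$, and suppose that $N$ is large and that all $\Lambda_i\le N^5$. Then the coefficients of $\omega$ are at most $N^{C}$. Let $\Omega$ be a basic $r$-form supported in $\sd\ge0.3$, with coefficients bounded by $1$. If $r+2m=N-1$, then
$$
|\langle\Omega\wedge\omega^m\rangle|\le\frac{m!}{(N-1)!}\,N^{C}(20\delta)^N\prod_i\Lambda_i.
$$
Here $C$ depends only on $r$, $\delta$ and $C_0$.
\end{corollary}
{\it Proof:} Put $E=\beta(\partial)$. By invariance $dE=-\iota_\partial d\beta$. So ii) and iii) bound the coefficients of $\beta$, $d\beta$, $dE$ and $\omega$ by a power of $N$. On the support of $\Omega$ we have $E\ge1/100$ and
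$$
\omega^m=E^{-m}(d\beta)^m-mE^{-m-1}\,dE\wedge\beta\wedge(d\beta)^{m-1}.
$$
We integrate over the slice $s_0=0$, which has volume $1/(N-1)!$. The integrand is a sum of at most $N^C$ terms $\lambda_1\wedge\ldots\wedge\lambda_l\wedge(d\beta)^{m'}$. Here $m'$ is $m$ or $m-1$, $l\le r+2$, and the $\lambda_i$ are covectors of norm at most $N^C$. Each term carries a factor of size at most $N^C100^{m}$.

Pass to the coordinates $\Lambda_is_i$. This contributes a Jacobian at most $\prod\Lambda_i$, and does not increase the norms of the covectors. The coefficient of such a term is then at most $m'!\prod|\lambda_i|$ times the Pfaffian of a compression of $a$ to a subspace of dimension $2m'$. Compression does not increase singular values. By the inequality of arithmetic and geometric means, this Pfaffian is at most
$$
\prod_{i\le2m'}\sigma_i^{1/2}\le\Big(\frac{\delta N}{2m'}\Big)^{2m'}\le(2\delta)^{2m'}.
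$$
The estimate follows. \cqfd

\section{Dirac operators}\label{sdir}

Let $M$ be oriented and of even dimension, and let $M_0\subset M$ be compact. Let $S_0,S_1$ be graded Clifford subbundles of a graded Clifford bundle $\Sb$. They are endowed with Clifford connections, and we suppose that they coincide outside $M_0$, together with these connections. Their Dirac operators satisfy the Lichnerowicz formula
$$
D_i^2=\nabla^*\nabla+\Rc_i.
$$

By \emph{geometric bounds} $\gf$ we mean the following data:
\begin{itemize}
\item the dimension of $M$ and the rank of $\Sb$;
\item a positive lower bound for the injectivity radius;
\item upper bounds for the curvatures of $M$, $S_0$, $S_1$ and for their covariant derivatives, up to a large order depending only on the dimension.
\end{itemize}
Throughout this section we assume:\\

\noindent$(*)$\quad The closed $R_*$-neighbourhood $M_*$ of $M_0$ is compact. On $M_*$ the geometry is bounded by $\gf$, and $\Rc_i\ge\kappa>0$.\\

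\noindent The radii and the constants $C_0,C_1$ below depend only on $(\gf,\kappa)$. The number $R_*$ is chosen last, much larger than all these radii. We also fix a holonomy relation of large range $\rho$. By Bishop's inequality and the bound on the injectivity radius, (\ref{vol}) holds with $C_0=C_0(\gf)$.

\begin{proposition}\label{pidem}
There are constants $r_0$ and $C_1\ge2$, and a $C^1$ family of idempotents $\eb_t$ on $\Sb\oplus\Sb$, $0<t\le1$, with the following properties. Put $\pb=1\oplus0$.
\begin{itemize}
\item[i)] $\eb_t-\pb$ is a kernel of propagation at most $r_0t$, supported over the $r_0$-neighbourhood $M_1$ of $M_0$.
\item[ii)] $\|\eb_t\|+t\|\dot\eb_t\|\le C_1$ and $\|\eb_t\|_\infty+t\|\dot\eb_t\|_\infty\le C_1t^{-\dim M}$.
\item[iii)] $\|\eb_1-\pb\|\le1/100$.
\item[iv)] If $\xi$ is a cocycle of degree $2k$ and radius at least $(2k+4)r_0t$, then
$$
\tau_\xi(\eb_t)=c_k\int_M\big(\AS(D_1)-\AS(D_0)\big)[\xi].
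$$
\end{itemize}
\end{proposition}
{\it Proof:} Let $D$ be $D_0$ or $D_1$. Suppose the Fourier transform of $\psi$ is smooth and supported in $[-\ell,\ell]$. Then $\psi(tD)$ has propagation at most $t\ell$. For $t\le1$ its kernel is $O(t^{-\dim M})$, by local elliptic estimates \cite{CGT}. Hence $\|\psi(tD)\|$ is bounded in terms of $\psi$ and $\gf$.

We first find an even function $h$ of this kind with $h(0)=1$ and $\|h(D)\|\le1/2$. Let $\vartheta$ be an even cut-off function supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. For $\ell\ge T\ge1$ put
$$
h_0(x)=\frac1{\sqrt{4\pi T}}\int\vartheta(s/\ell)\,e^{-s^2/4T}\cos(sx)\,ds.
$$
For every $l$, one has $|h_0(x)-e^{-Tx^2}|\le C_l(1+|x|)^{-l}e^{-\ell^2/20T}$.

Let $\Delta$ be the Dirichlet realization of $D^2$ on the ball of radius $\ell+2$ about a point $y$ of a development. By finite propagation, $h_0(D)(y,\cdot)=h_0(\sqrt\Delta)(y,\cdot)$. By the elliptic estimate at $y$, this section differs from $e^{-T\Delta}(y,\cdot)$ by $O(e^{-\ell^2/20T})$ in $L^2$. The difference is thus $O(e^{C\ell-\ell^2/20T})$ in $L^1$.

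Since $\Rc_i\ge\kappa$, Kato's inequality bounds $|e^{-T\Delta}(y,y')|$ by $e^{-\kappa T}$ times the scalar Dirichlet heat kernel \cite{HSU,G}. The latter has integral at most $1$. Therefore
$$
\|h_0(D)\|\le(1+\ell)\big(e^{-\kappa T}+Ce^{C\ell-\ell^2/20T}\big).
$$
Take $\ell$ to be a large fixed multiple of $T$, and then take $T$ large. The function $h=h_0/h_0(0)$ has the required properties.

Now use $H=h^l$ in (\ref{idem}). We have
$$
xH=(xh)\,h^{l-1},\qquad HQ=\frac{h(1-h)}{x}\ h^{l-1}\sum_{j<l}h^j.
$$
So the kernel part of $e(D)$ has norm $O(2^{-l})$. Extend $e(tD_i)$ to $\Sb$, using the projection onto the odd part on the orthogonal complement of $S_i$. Call the resulting idempotent $e_i$. The difference $e_1-e_0$ is a kernel supported near $M_0$. Set
$$
z=\begin{pmatrix}e_0&1-e_0\\1-e_0&e_0\end{pmatrix},\qquad\eb_t=z\,\big(e_1\oplus(1-e_0)\big)\,z.
$$
Then $z^2=1$ and $z(e_0\oplus(1-e_0))z=\pb$. Thus $\eb_t$ is an idempotent, and
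$$
\eb_t=\pb+z\,\big((e_1-e_0)\oplus0\big)\,z.
$$
This gives i) and ii). It also gives iii), once $l$ has been fixed large enough.

By Lemma \ref{lhom} it suffices to prove iv) for arbitrarily small $t$. Let $X$ be the double of a compact domain containing $M_1$ in its interior. After a deformation near the boundary, the metric and the Clifford bundles extend to $X$, with $S_0=S_1$ outside $M_0$, as in the relative index theorem \cite{GL}. The germ of $\xi$ along the diagonal extends by pullback under a smooth map $X\to M$ equal to the identity near $M_1$.

On $X$, the invertible operators $1+(e^{i\pi u}-1)(1-z)/2$ join $1$ to $z$. They and their inverses have small propagation. Lemma \ref{lhom} then yields
$$
\tau_\xi(\eb_t)=\tau_\xi(e_1)+\tau_\xi(1-e_0),\qquad0=\tau_\xi(\pb)=\tau_\xi(e_0)+\tau_\xi(1-e_0).
$$
Subtract the second identity from the first and apply Theorem \ref{tcm}. \cqfd

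\begin{theorem}\label{tquant}
There is a number $R_*=R_*(\gf,\kappa)$ with the following property. Assume $(*)$. Let $M$ carry a holonomy relation of range $\rho$, and let $\xi$ be a cocycle of degree $2k$ and radius $R_*$. If $\rho\ge\rho_0(\gf,\kappa,k)$, then
$$
\Big|\int_M\big(\AS(D_1)-\AS(D_0)\big)[\xi]\Big|\le\vol(M_*)\,\sup|\xi|\ e^{-\rho^{1/5}}.
$$
\end{theorem}
{\it Proof:} Put $\delta=1/(40C_1)$, and let $R$ be given by Proposition \ref{pconn}. We require $R_*\ge r_0+10R$, in addition to what was needed in Proposition \ref{pidem}. Let $N$ be the largest even integer $\le\rho^{1/4}$, and write $N-2=n=2k+2m$. In this proof $C$ depends on $(\gf,\kappa,k)$. We may assume $\sup|\xi|=1$.

\smallskip\noindent{\it The cut-off cocycle.} Choose a smooth function $\chi_1$ with values in $[0,1]$, equal to $0$ on $[0,0.51]$ and to $1$ on $[0.55,1]$. On the loops with $\sd\le0.4$ put
$$
g_i=\sum_jt_jf(y_i,y_j),\qquad\mu_i=\frac{t_i\,\chi_1(g_i)}{\sum_jt_j\,\chi_1(g_j)}.
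$$
Since $\sum t_ig_i=1-\sd\ge0.6$, the denominator is at least $1/9$.

If $g_i>1/2$, the loop spends more than half of its time in $B(y_i,R)$. So the vertices with $g_i>1/2$ form a set of diameter at most $2R$. Substituting $\mu$ for $t$ in (\ref{whit}) therefore gives a closed basic form $\Xi(\mu)$ on these loops. It is compatible with deletion and relabelling, and its coefficients are at most $N^C$.

Let $\chi$ be a smooth function of $\sd$, equal to $1$ for $\sd\le0.3$ and supported in $\sd<0.4$. With $\omega$ the curvature of (\ref{alpha}), consider the basic natural $n$-form
$$
\Omega=\chi\ \Xi(\mu)\wedge\omega^m,\qquad d\Omega=d\chi\wedge\Xi(\mu)\wedge\omega^m.
$$
Corollary \ref{cpf} gives
\be
|\langle\Omega\rangle|\le N^{CN},\qquad|\langle d\Omega\rangle|\le\frac{m!}{(n+1)!}\,N^C(2C_1)^{-N}\prod_i\Lambda_i. \label{est}
\ee

\smallskip\noindent{\it Small propagation.} Let $t_0=1/(Nr_0)$. The loops involved in $I(\Omega,\eb_{t_0})$ have diameter at most $1$. On such loops $\chi=1$ and $\mu=t$. Applying Lemma \ref{lper} $m$ times, we obtain
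$$
I(\Omega,\eb_{t_0})=\pm\frac{(2k)!}{k!}\,\frac{(k+m)!}{n!}\,\tau_\xi(\eb_{t_0}).
$$
In particular
\be
|\tau_\xi(\eb_{t_0})|\le\frac{n!}{m!}\,|I(\Omega,\eb_{t_0})|. \label{start}
\ee

\smallskip\noindent{\it First homotopy.} Let $t$ run from $t_0$ to $1$. Combine (\ref{bound}), (\ref{hom}), (\ref{est}) and Proposition \ref{pidem} ii). Both $\rho$ and $1/t_0$ are bounded by powers of $N$, so that
\be
|I(\Omega,\eb_{t_0})-I(\Omega,\eb_1)|\le\frac{m!}{n!}\,N^C2^{-N}\vol(M_1). \label{first}
\ee

\smallskip\noindent{\it Second homotopy.} Put $A=\eb_1-\pb$. For $0\le u\le1$, let
$$
b=\pb+uA,\qquad c=b-b^2=(u-u^2)A^2,\qquad\hat b=\frac12+\Big(b-\frac12\Big)\sum_{j=0}^{N^2}\binom{2j}{j}c^j.
$$
The path $\hat b$ joins $\pb$ to $\eb_1$, and $\|\hat b\|\le2$. The kernel $\hat b-\pb$ is supported over $M_1$, and its propagation is $O(N^2)$. The loops which occur thus have length $O(N^3)$, which is less than $\rho/100$.

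The sum in the definition of $\hat b$ is a truncation of the series $(1-4c)^{-1/2}$, and $(b-1/2)^2=1/4-c$. Hence $\hat b^2-\hat b$ is a polynomial in $c$ divisible by $c^{N^2+1}$, in which the coefficient of $c^j$ is $O(j4^j)$. Since $\|A\|\le1/100$, this polynomial and its derivative in $u$ are $O(2^{-N^2})$, both for $\|\cdot\|$ and for $\|\cdot\|_\infty$.

Apply Lemma \ref{lhom} to $\hat b$. The main term is estimated as in (\ref{first}), and the error terms by the first inequality of (\ref{est}). As $I(\Omega,\pb)=0$,
\be
|I(\Omega,\eb_1)|\le\Big(\frac{m!}{n!}\,N^C2^{-N}+N^{CN}2^{-N^2}\Big)\vol(M_1). \label{second}
\ee
Together, (\ref{start}), (\ref{first}) and (\ref{second}) give $|\tau_\xi(\eb_{t_0})|\le N^C2^{-N}\vol(M_1)$ for large $N$. The theorem follows from Proposition \ref{pidem} iv). \cqfd

\section{Foliations}\label{sfol}

Let $V$, $F$, $\nu$ and $x$ be as in the introduction. Passing to a double cover, we may suppose that $F$ and $\nu$ are oriented.

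We may also replace $V$ by $V\times S^1$, and multiply $x$ by the generator of $H^1(S^1)$. If the circle is added to the leaves, $\Gamma$ is replaced by $\Gamma\times\zz$. If it is added to the transversal, $\Gamma$ is replaced by its product with the manifold $S^1$. Neither operation affects the hypotheses or the numbers to be computed. So we assume that the rank of $F$ is even, that the codimension $q$ is a positive multiple of $4$, and that $x$ has even degree $2k$.

Let $W\to V$ be the bundle of Euclidean metrics on $\nu$. Over a foliation chart with coordinates $(y,b)$, where $b$ is transverse, a point of $W$ is a triple $(y,b,u)$ with $u$ a positive definite matrix. The sets on which $b$ and $u$ are constant define a lifted foliation, still denoted by $F$.

The vertical bundle $\Vc\cong S^2\nu^*$ is oriented and has even rank. It carries the metric $|\dot u|_u^2=\mathrm{tr}\,(u^{-1}\dot u)^2$, for which the fibers of $W$ are complete, simply connected and nonpositively curved. Choose a complement $\nu'$ of $F\oplus\Vc$ in $TW$. It is isomorphic to the pullback of $\nu$, and so carries the tautological metric $|\cdot|_u$. For $\lambda\ge1$ define
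$$
g_\lambda=g^F\oplus\lambda^2g^{\Vc}\oplus\lambda^4g^{\nu'}.
$$
In coordinates this reads
\be
g_\lambda=g^F_{y,b}(dy+\zeta\,db)+\lambda^2|du+\zeta'db|_u^2+\lambda^4|db|_u^2, \label{metric}
\ee
with $\zeta,\zeta'$ smooth in $(y,b,u)$. We give $\Vc$, $\nu'$ and their sum the orthogonal projections of the Levi-Civita connection of $g_\lambda$.

Fix a section of $W\to V$. For $w\in W$, let $\sigma(w)\in\Vc_w$ be the vector whose exponential in the fiber is the value of this section. Norms of vertical vectors refer to $g^{\Vc}$. On the complexified exterior algebra $\Lambda\Vc$, let $\varepsilon$ be the signature grading and let $c$ be the self-adjoint Clifford multiplication. For $A\ge1$ put
$$
P_1=\tfrac12\big(1+\cos\vartheta\ \varepsilon+\sin\vartheta\ c(\sigma/|\sigma|)\big),\qquad P_0=\tfrac12(1-\varepsilon).
$$
Here $\vartheta$ is a fixed smooth function of $|\sigma|/A$, equal to $0$ near $0$ and to $\pi$ on $[1,\infty)$. The two projections agree outside the compact set $M_0=\{|\sigma|\le A\}$.

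If $F$ is spin, let $S$ be the graded tensor product of the spinor bundle of $F$ with $\Lambda(\nu'\oplus\Vc)$. If $TV$ is spin, use instead the spinor bundle of $F\oplus\nu'$ and $\Lambda\Vc$. The exterior algebras carry their signature gradings. In both cases $S$ is locally the spinor bundle of $W$, twisted by the spinors of $\nu'\oplus\Vc$ or of $\Vc$. This description defines its Clifford connection.

Let $\mathscr E$ be any tensor product of complexified exterior powers of $\nu'$. Put
$$
\Sb=S\otimes\mathscr E\otimes\Lambda\Vc,\qquad S_i=P_i\Sb,
$$
where the last two factors are ungraded. Endow $S_i$ with the compressed connection, and let $D_i$ be its Dirac operator for $g_\lambda$.

\begin{lemma}\label{lgeo}
There are constants $A$, $\kappa>0$, $C$ and geometric bounds $\gf$ with the following property. On any compact subset of $W$, for all sufficiently large $\lambda$, the geometry is bounded by $\gf$, one has $\Rc_i\ge\kappa$, and the function $|\sigma|$ is locally $C$-Lipschitz for $g_\lambda$.
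\end{lemma}
{\it Proof:} In (\ref{metric}) substitute $b=b_0+\lambda^{-2}\bar b$ and $u=u_0+\lambda^{-1}\bar u$. As $\lambda\to\infty$ the metric converges to the Riemannian product
$$
g^F_{y,b_0}(dy)+|d\bar u|_{u_0}^2+|d\bar b|_{u_0}^2
$$
of a plaque with a Euclidean space. The convergence is smooth on bounded sets, and uniform for $(b_0,u_0)$ in a compact set. In the limit $\Vc$ and $\nu'$ are trivial flat bundles, and $\sigma$ depends only on $y$.

The inverse of the exponential map of a fiber is $1$-Lipschitz, by nonpositive curvature. Hence $|d_y\sigma|$ is bounded in terms of the leafwise derivative of the fixed section, independently of $u_0$. This gives the Lipschitz bound. It also gives $|d_yP_1|=O(1/A)$.

The limit of $\Rc_i$ is therefore one quarter of the scalar curvature of the plaque, up to $O(A^{-2})$. Fix $A$ so large that this limit is at least $2\kappa$ for some $\kappa>0$. The limiting geometries are uniformly bounded over all of $W$, since the plaques come from the compact manifold $V$ and $P_1=P_0$ outside $M_0$. \cqfd\\

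Let $R_*=R_*(\gf,\kappa)$ be given by Theorem \ref{tquant}, and put
$$
M=\{|\sigma|<A+CR_*+1\}.
$$
This is a relatively compact open subset of $W$, independent of $\lambda$. For large $\lambda$, condition $(*)$ holds on $(M,g_\lambda)$. The volume of $M$ is a constant times a power of $\lambda$.

The next two lemmas concern case a). Fix a finite $\Gamma$-atlas whose charts are relatively compact in larger ones, and use coordinates on $B$ as transverse coordinates. Each arrow $\gamma_{ab}(v)$ extends to a unique local bisection of $\Gamma$. By compactness these bisections are defined on balls of a fixed radius, with bounded derivatives.

\begin{lemma}\label{lrel}
For large $\lambda$, the cocycle $(\gamma_{ab})$ induces on $(M,g_\lambda)$ a holonomy relation of range $\rho=\lambda^{1/2}$.
\end{lemma}
{\it Proof:} Cut a path $c$ of length $\le\rho$ into $O(\rho)$ arcs, each lying over a chart. Let $(b_i,u_i)$ be the transverse coordinates of the initial point of the $i$-th arc. By (\ref{metric}), along an arc $b$ varies by $O(\lambda^{-2})$ and $u$ by $O(\lambda^{-1})$.

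The bisection attached to the $i$-th change of chart acts on $B$ by a local diffeomorphism $h_i$. It satisfies $h_i(b_i)=b_{i+1}+O(\lambda^{-2})$. Moreover $u$ transforms as a metric and stays in a compact set. So on the ball of radius $1/\lambda$ about $b_i$, the map $h_i$ is $(1+O(1/\lambda))$-Lipschitz from $|\cdot|_{u_i}$ to $|\cdot|_{u_{i+1}}$.

Since $\rho/\lambda\to0$, induction along the path shows that the product $\gamma_c$ of these bisections is defined on the ball $T_c$ of radius $1/(2\lambda)$ about $b_1$. It sends $b_1$ to within $O(\rho\lambda^{-2})=o(1/\lambda)$ of the transverse coordinate of the endpoint of $c$. By the cocycle identity, $\gamma_c$ depends only on $c$ and on the first and last charts. It is unchanged by a small deformation of $c$ with fixed endpoints.

Declare $c\sim c'$ when the two paths have the same endpoints and $\gamma_c=\gamma_{c'}$ on $T_c$, for the same first and last charts. Since $\Gamma$ is \'etale and Hausdorff, the set where two bisections agree is open and closed. It is therefore enough that they agree at one point of the ball $T_c$.

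Near the initial point, the bisection of $c_1cc_2$ is the product of those of the three pieces. The bisection of $c_1$ carries that point into $T_c$. This proves condition ii) of Definition \ref{drel}. The same argument shows that the relation does not depend on the choice of charts. \cqfd

\begin{lemma}\label{lcoc}
For large $\lambda$, the pullback of $x$ to $M$ is represented by a cocycle $\xi$ of radius $R_*$, with $\sup|\xi|$ bounded independently of $\lambda$.
\end{lemma}
{\it Proof:} Let $\Gamma^{(l)}$ be the manifold of composable $l$-tuples. Let $C^{l,r}$ be the space of germs along the diagonal of smooth functions on $(\Gamma^{(l)})^{r+1}$. With the simplicial and Alexander--Spanier differentials, this double complex computes $H^\bullet(B\Gamma;\rr)$. Indeed it is naturally quasi-isomorphic to the simplicial de Rham complex \cite{BSS}. Choose a total cocycle $(x_{l,r})$, $l+r=2k$, whose class pulls back to $x$.

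Take a configuration $(y_i)$ of diameter $\le R_*$, and for each $i$ a chart $a_i$ containing the image of $y_i$. Let $b_i$ be its transverse coordinate. Let $\gamma_{ij}$ be the bisection of a short path from $y_j$ to $y_i$ in the development. By Lemma \ref{lrel} it is well defined, and $\gamma_{ij}\gamma_{jl}=\gamma_{il}$.

For indices $i_0,\ldots,i_l$ and $j$, evaluate $(\gamma_{i_0i_1},\ldots,\gamma_{i_{l-1}i_l})$ at the source point $\gamma_{i_lj}(b_j)$. This gives a point of $\Gamma^{(l)}$. It lies in a compact set independent of $\lambda$, because the paths have bounded length. When $j$ varies, it moves by $O(\lambda^{-2})$. For large $\lambda$ we may therefore evaluate $x_{l,r}$ on the $r+1$ points given by $j_0,\ldots,j_r$. The values are uniformly bounded, and they form a total cocycle in the indices $(i_0,\ldots,i_l;j_0,\ldots,j_r)$.

Apply the Alexander--Whitney map. That is, sum over $l$, with the usual signs, the values at $(0,\ldots,l\,;\,l,\ldots,2k)$. The result is a cocycle in the pairs $(y_i,a_i)$. Average over the charts $a_i$ with a smooth partition of unity, and antisymmetrize. We obtain a bounded cocycle $\xi$ of radius $R_*$.

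Near the diagonal, this construction applies a chain map from the \v Cech--Alexander--Spanier complex of the cover to the Alexander--Spanier complex. Before antisymmetrization, that map is the identity on global cochains. Hence $[\xi]$ is the pullback of $x$. \cqfd

\begin{theorem}\label{tmain}
Let $F$ be a foliation of a closed oriented manifold $V$, with normal bundle $\nu$. Suppose that $F$ or $TV$ is spin, and that $F$ has a metric of positive scalar curvature along the leaves. Let $x\in H^\bullet(V;\rr)$ be pulled back either
\begin{itemize}
\item[a)] from $B\Gamma$, where $\Gamma$ is Hausdorff and $F$ is a $\Gamma$-foliation, or
\item[b)] from $B\pi_1(V)$.
\end{itemize}
Then $\int_V\Ah(F)\,\mathcal P(\nu)\,x=0$ for every polynomial $\mathcal P(\nu)$ in the Pontryagin classes of $\nu$.
\end{theorem}
{\it Proof:} In case a), use the relation and the cocycle of Lemmas \ref{lrel} and \ref{lcoc}.

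In case b), call two paths with the same endpoints equivalent when their projections to $V$ are homotopic with fixed endpoints. This is a holonomy relation of any range, and we again take $\rho=\lambda^{1/2}$. Represent $x$ by an antisymmetric homogeneous group cocycle $\mathsf c$. Choose a smooth compactly supported function $\varrho$ on the universal cover of $V$ whose translates sum to $1$. Then
$$
\xi=\sum\mathsf c(g_0,\ldots,g_{2k})\prod_i\varrho(g_i^{-1}y_i)
$$
is a cocycle of radius $R_*$ representing $x$, bounded independently of $\lambda$.

In both cases Theorem \ref{tquant} gives, for large $\lambda$,
$$
\Big|\int_W\big(\AS(D_1)-\AS(D_0)\big)\,x\Big|\le C\lambda^{C}e^{-\lambda^{1/10}}.
$$
The left-hand side is a characteristic number, independent of $\lambda$. It therefore vanishes.

It remains to compute this number. Up to a nonzero constant, $\AS(D_1)-\AS(D_0)$ represents
$$
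\Ah(F)\,\Ah(\nu\oplus\Vc)\,\prod_j2\cosh(z_j/2)\ \ch(\mathscr E)\,\big(\ch\,P_1-\ch\,P_0\big).
$$
Here $\pm z_j$ are the Chern roots of $\nu\oplus\Vc$ or of $\Vc$, according to the choice of $S$. The class $[P_1]-[P_0]$ is, up to sign, that of the symbol $c(\sigma):\Lambda^+\Vc\to\Lambda^-\Vc$. Its Chern character integrates along the fibers to $\pm\prod_j2\sinh(v_j)/v_j$, where $\pm v_j$ are the Chern roots of $\Vc$. Since $\Vc\cong S^2\nu^*$, we conclude that
$$
\int_V\Ah(F)\,\mathcal Q(\nu)\,\ch(\mathscr E)\,x=0.
$$
In this formula $\mathcal Q$ is a universal power series in Pontryagin classes, with nonzero constant term.

The bundle $\mathscr E$ is an arbitrary tensor product of exterior powers of $\nu$. By means of the Adams operations, the classes $\ch(\mathscr E)$ span all polynomials in the Pontryagin classes of $\nu$. As $\mathcal Q(\nu)$ is invertible in this ring, the theorem follows. \cqfd

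\begin{corollary}
Let $F$ be a foliation of a closed oriented manifold $V$, with $F$ or $TV$ spin. Then $F$ has no leafwise metric of positive scalar curvature in either of the following cases:
\begin{itemize}
\item[i)] the leaves are aspherical and the monodromy groupoid is Hausdorff;
\item[ii)] $V$ is aspherical.
\end{itemize}
\end{corollary}
{\it Proof:} In case i), let $\Gamma$ be the monodromy groupoid reduced to a complete transversal. The universal covers of the leaves are contractible, so $\varpi:V\to B\Gamma$ is a weak homotopy equivalence \cite{H}. In case ii) the same is true of $V\to B\pi_1(V)$. In both cases the orientation class of $V$ is one of the classes $x$ allowed in Theorem \ref{tmain}. For this class $\int_V\Ah(F)\,x\ne0$. \cqfd

\end{document}
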